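\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{tm}{Theorem}
\newtheorem{proposition}[tm]{Proposition}
\newtheorem{lemma}[tm]{Lemma}
\newtheorem{corollary}[tm]{Corollary}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}

\begin{document}

\title[Linear rank growth in every degree]{Linear growth of ranks of elliptic curves over number fields of every degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that for every $d$ there is an elliptic curve of rank at least $d/2$ over a number field of degree $d$. A single curve over $\Q$ works for all $d$. The proof constructs, for any finite abelian group $G$, an extension of an imaginary quadratic field with group $G$ over which a Heegner point generates the regular representation.
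\end{abstract}
\maketitle

\section{Introduction}

A basic question about an elliptic curve $E/\Q$ is how large its rank can become over a number field $K$ of given degree $d$. Honda \cite{hon} conjectured an upper bound
\begin{equation}\label{honda}
\rank E(K)\leq C_E\, d.
\end{equation}
This paper concerns the opposite problem: is linear growth attained in every degree?

It is known to be attained along special sequences of degrees. The work of Cornut \cite{cor} and Vatsal \cite{vat} on Heegner points gives linear growth in suitable anticyclotomic $\Z_p$-extensions, where the degree is essentially a high power of one prime. Mazur and Rubin \cite{mr} proved linear lower bounds for $p^\infty$-Selmer ranks in dihedral extensions of degree $2p^k$. These become bounds for the rank if Tate--Shafarevich groups are finite. Multiquadratic fields were recently studied by Costa and Lozano-Robledo \cite{cl}.

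For a general $d$, the parity conjecture predicts a rank of about $d/2$ over the degree $d$ subfields of suitable dihedral fields. The unconditional results that we know of for general $d$ are far weaker. For example, Lemke Oliver and Thorne \cite{lt} produce many fields of degree $d$ over which the rank increases by at least one.

Our main result gives the predicted rank unconditionally. By the \emph{analytic rank} we mean the order of vanishing of the $L$-function at $s=1$.

\begin{tm}\label{main}
Let $E/\Q$ be an elliptic curve of analytic rank $r\leq 1$, and let $d\geq 2$. Suppose that $E[p]$ is absolutely irreducible for every prime $p\mid d$. Then there are infinitely many number fields $K$ of degree $d$ over which both the rank and the analytic rank of $E$ are equal to
$$
\begin{cases}
d/2 & \text{if $d$ is even},\\
r+(d-1)/2 & \text{if $d$ is odd}.
\end{cases}
$$
\end{tm}

For odd $p$ the hypothesis says that $E$ has no rational $p$-isogeny, which is automatic for $p>163$ by Mazur's theorem \cite{maz}. For $p=2$ it says that $\Q(E[2])$ has degree $6$. The curve $y^2+y=x^3-x$ of conductor $37$ has analytic rank $1$, and all its mod $p$ representations are surjective \cite[\S 5.5]{ser}. This answers the question above.

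\begin{corollary}\label{37}
For every $d\geq 2$, the curve $y^2+y=x^3-x$ has rank exactly $\lceil d/2\rceil$ over infinitely many number fields of degree $d$.
\end{corollary}

At the cost of a smaller constant, we can drop the hypothesis on $E[p]$ and, for most $d$, the hypothesis on the analytic rank.

\begin{tm}\label{general}
For every elliptic curve $E/\Q$ there is a constant $c>0$ such that $E$ has rank at least $cd-1$ over some number field of degree $d$
\begin{itemize}
\item[a)] for every $d$, if $E$ has analytic rank at most $1$;
\item[b)] for every even $d$;
\item[c)] for every $d$ outside a set of density zero, if $E$ does not have complex multiplication.
\end{itemize}
\end{tm}

For curves of analytic rank at least $2$ we do not reach all odd degrees. We also prove nothing about the upper bound \eqref{honda}.

Both theorems are proved by showing that Heegner points have nonzero components at many ring class characters of prescribed order. Components at two characters whose ratio has $p$-power order are congruent modulo a prime above $p$. When $d$ is a power of $p$ and the basic Heegner point is not divisible by $p$, this congruence is enough, and we regard that case as known (compare \cite{dar1}). In general, the components obtained while treating one prime factor of $d$ may be highly divisible by the next one. We deal with this by adding many auxiliary primes to the conductor. Ramsey's theorem then supplies a whole cyclic group of characters on which the congruence holds modulo an arbitrarily high power of $p$.

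The closest earlier work concerns the values $L(E,\chi,1)$ for Dirichlet characters $\chi$ of fixed order. Fearnley, Kisilevsky and Kuwata \cite{fkk} obtained nonvanishing from congruences of this kind. The idea of using many auxiliary primes whose Euler factors are $p$-adic units is due to Kriz and Nordentoft \cite{kn}, who use it to construct horizontal $p$-adic $L$-functions. Proposition \ref{badp} is in the spirit of their nonvanishing results.

\section{Conventions and notation}\label{notation}

Throughout, $E/\Q$ has conductor $N$, and $a_\ell$ is its trace of Frobenius at $\ell$. We write $\rho_p$ for the representation on the $p$-adic Tate module, $v_p$ for the $p$-adic valuation and $\zeta_m$ for a primitive $m$th root of unity. Number fields are subfields of $\C$, and $\tau$ is complex conjugation. The group of complex characters of a finite abelian group $G$ is denoted by $\widehat G$, and characters are extended linearly to $\Z[G]$.

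We call an imaginary quadratic field $F$ \emph{admissible} if every prime dividing $6N$ splits in it. From now on $F$ is admissible, of discriminant $D$. In particular, its only units are $\pm1$. If $E$ has complex multiplication, its CM field is ramified only at primes dividing $N$, and so differs from $F$.

A \emph{level} is a squarefree positive integer $n$ coprime to $ND$. Let $H_n$ be the ring class field of $F$ of conductor $n$, and put $G_n=\Gal(H_n/F)$. The field $H_n$ is Galois over $\Q$, and $\tau$ acts on $G_n$ by inversion. If $n\mid n'$, we view $\widehat G_n$ as a subgroup of $\widehat G_{n'}$.

Fix a modular parametrization $X_0(N)\to E$ sending $\infty$ to $0$, and an ideal $\mathfrak N$ with $\mathcal O_F/\mathfrak N\simeq\Z/N\Z$. Let $\mathcal O_n$ be the order of conductor $n$. The Heegner point $y_n\in E(H_n)$ is the image of the point
$$\C/\mathcal O_n\longrightarrow \C/(\mathfrak N\cap\mathcal O_n)^{-1}$$
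of $X_0(N)$. For $\chi\in\widehat G_n$ put
$$y_n(\chi)=\sum_{\sigma\in G_n}\chi(\sigma)^{-1}\sigma y_n\in E(H_n)\otimes\C.$$
This vector lies in the $\chi$-eigenspace. Letting automorphisms of $\C$ act on the second factor, we see that if $y_n(\chi)\neq0$, then the same holds for every generator of $\langle\chi\rangle$.

We use the following known facts.

\begin{itemize}
\item[(H1)] Let $\ell_1,\dots,\ell_s$ be distinct primes that split in $F$ and do not divide $nN$, and let $n'=n\ell_1\cdots\ell_s$. Then $\Gal(H_{n'}/H_n)\simeq\prod_i\Z/(\ell_i-1)\Z$ and
$$\Tr_{H_{n'}/H_n}y_{n'}=\prod_{i=1}^s(a_{\ell_i}-\sigma_i-\sigma_i^{-1})\,y_n,$$
where $\sigma_i\in G_n$ is the Frobenius element of a prime above $\ell_i$. See \cite[Chapter 3]{dar2}.

\item[(H2)] If $y_n(\chi)\neq0$, then $L(E/F,\chi,s)$ has a simple zero at $s=1$. Conversely, if $E/F$ has analytic rank $1$, then $y_1(1)\neq0$. This follows from the Gross--Zagier formula \cite{gz} and its extension to ring class characters \cite[Theorem 1.1]{cst}.

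\item[(H3)] If $y_n(\chi)\neq0$, then the $\chi$-eigenspace of $E(H_n)\otimes\C$ has dimension $1$. See \cite{bd} and \cite[Theorem 3.2]{nek}. For CM curves the latter theorem applies because $H_n$, being unramified at the primes dividing $N$, does not contain the CM field.

\item[(H4)] Every $E/\Q$ has a quadratic twist of analytic rank at most $1$. If $E$ itself has analytic rank $r\leq1$, then $\rank E(\Q)=r$. In that case, for every $d$ there are infinitely many admissible $F$ in which all primes dividing $d$ split and over which $E$ has analytic rank $1$. See \cite{bfh,gz,kol}.
\end{itemize}

In (H2) and (H3) the conductor $f$ of $\chi$ may be a proper divisor of $n$, since the norm relations show that $y_n(\chi)$ is a scalar multiple of $y_f(\chi)$.

\section{Ranks over dihedral fields}

In this section we reduce the problem to the nonvanishing of the vectors $y_n(\chi)$.

\begin{lemma}\label{dihedral}
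Let $A$ be a subgroup of $\widehat G_n$, let $L/F$ be the extension that it cuts out, and let $K$ be the subfield of $L$ fixed by $\tau$. Thus $[L:\Q]=2|A|$ and $[K:\Q]=|A|$. Put $S=\{\chi\in A: y_n(\chi)\neq0\}$.
\begin{itemize}
\item[a)] We have $\rank E(K)\geq\frac12\#\{\chi\in S:\chi^2\neq1\}$.
\item[b)] If $S=A$, then $E(L)\otimes\C$ is the regular representation of $\Gal(L/F)$, and $E/L$ has rank and analytic rank $|A|$.
\item[c)] If $S=A$ and $|A|$ is odd, then the rank and the analytic rank of $E$ both increase by exactly $(|A|-1)/2$ from $\Q$ to $K$.
\end{itemize}
\end{lemma}
\begin{proof}
Decompose $V=E(L)\otimes\C$ into eigenspaces $V_\chi$ with $\chi\in A$. Each $V_\chi$ is also the $\chi$-eigenspace of $E(H_n)\otimes\C$, so it is nonzero for $\chi\in S$. We have $E(K)\otimes\C=V^\tau$, and $\tau$ interchanges $V_\chi$ and $V_{\chi^{-1}}$. Hence each pair $\{\chi,\chi^{-1}\}$ with $\chi^2\neq1$ contributes $\dim V_\chi$ to the rank of $E(K)$. This proves a).

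Part b) follows from (H2), (H3) and the factorization of $L(E/L,s)$ into the functions $L(E/F,\chi,s)$.

In c), the only character with $\chi^2=1$ is the trivial one, and $V_1^\tau=E(\Q)\otimes\C$. This gives the rank. The analytic rank is obtained from (H2) and
$$L(E/K,s)=L(E/\Q,s)\prod L(E/F,\chi,s),$$
where $\chi$ runs over one member of each pair $\{\chi,\chi^{-1}\}$ of nontrivial characters in $A$.
\end{proof}

\section{Auxiliary results}

Let $F^{ab}$ be the maximal abelian extension of $F$, and let $\Gamma=\Gal(\overline\Q/F^{ab})$. As $F^{ab}$ contains all roots of unity, $\det\rho_p$ is trivial on $\Gamma$. Define
$$c_p=\min_{g\in\Gamma}v_p\bigl(2-\tr\rho_p(g)\bigr).$$
This number will control both the torsion over ring class fields and the Euler factors in (H1).

\begin{lemma}\label{cp}
\begin{itemize}
\item[a)] The number $c_p$ is finite for every $p$.
\item[b)] If $p\nmid D$ and $E[p]$ is absolutely irreducible, then $c_p=0$. In particular, $c_p=0$ for all but finitely many $p$.
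\item[c)] The group $E(F^{ab})[p^\infty]$ is killed by $p^{c_p}$.
\end{itemize}
\end{lemma}
\begin{proof}
Consider a two-dimensional representation of $\Gal(\overline\Q/F)$ over a field, in which every element of $\Gamma$ has determinant $1$ and trace $2$. Then $\Gamma$ acts unipotently, so it fixes a nonzero subspace. The group $\Gal(\overline\Q/F)$ acts on the space of fixed vectors through an abelian quotient. Hence the representation is not absolutely irreducible.

Since $F$ is not a CM field of $E$, we have $\operatorname{End}_F(E)=\Z$. By Faltings' theorem \cite{fal}, the rational Tate module is absolutely irreducible over $F$. This proves a).

If $p\nmid D$, then $F$ is ramified at a prime not dividing $Np$, so $F\not\subset\Q(E[p])$. The Galois groups of $\Q$ and of $F$ therefore have the same image in $\operatorname{Aut}E[p]$. This proves b).

Finally, a point of $p$-power order fixed by $g\in\Gamma$ is killed by $\det(\rho_p(g)-1)=2-\tr\rho_p(g)$. This proves c).
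\end{proof}

We will detect nonzero vectors by homomorphisms $\lambda:E(H_n)\to\Z$, extended $\C$-linearly to $E(H_n)\otimes\C$. The next lemma carries such a homomorphism to any higher level, with bounded loss at $p$.

\begin{lemma}\label{extend}
Let $n\mid n'$ be levels and let $\lambda\in\Hom(E(H_n),\Z)$. There are a positive integer $u$ with $v_p(u)\leq c_p$ and a homomorphism $\lambda':E(H_{n'})\to\Z$ whose restriction to $E(H_n)$ is $u\lambda$.
\end{lemma}
\begin{proof}
Let $u$ be the exponent of $E(H_{n'})_{tors}$. Then $v_p(u)\leq c_p$ by Lemma \ref{cp} c). Let $B\subset E(H_{n'})$ be the group of points having a positive multiple in $E(H_n)$. For $P\in B$ and $\sigma\in\Gal(H_{n'}/H_n)$, the point $\sigma P-P$ is torsion. Hence $uP\in E(H_n)$, and $P\mapsto\lambda(uP)$ is a homomorphism $B\to\Z$. It extends to $E(H_{n'})$, because $E(H_{n'})/B$ is finitely generated and torsion-free.
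\end{proof}

We now choose the auxiliary primes and move the problem into a group ring.

\begin{lemma}\label{theta}
Let $n$ be a level, $\lambda\in\Hom(E(H_n),\Z)$, $m=p^k$ with $k\geq1$, and $t\geq1$. There exist a level $n'$ divisible by $n$, a subgroup $X\subset\widehat G_{n'}$, an element $\theta\in\Z[G_{n'}]$ and a nonzero integer $b$ such that:
\begin{itemize}
\item[a)] $X\simeq(\Z/m\Z)^t$ and $X\cap\widehat G_n=\{1\}$;
\item[b)] $v_p(b)\leq c_p(t+|G_n|+1)$;
\item[c)] $\chi(\theta)=b\,\lambda(y_n(\chi))$ for all $\chi\in\widehat G_n$;
\item[d)] if $\xi\in\widehat G_{n'}$ and $\xi(\theta)\neq0$, then $y_{n'}(\xi)\neq0$.
\end{itemize}
\end{lemma}
\begin{proof}
Put $s=t+|G_n|$, and choose $g\in\Gamma$ attaining the minimum $c_p$. By Chebotarev's theorem there are distinct primes $\ell_1,\dots,\ell_s$, not dividing $pnND$, whose Frobenius class in $H_n(\zeta_m,E[p^{c_p+1}])/\Q$ is that of $g$. Since $g$ fixes $H_n(\zeta_m)$, each $\ell_i$ splits completely in $H_n$ and is congruent to $1$ modulo $m$. Moreover, $v_p(a_{\ell_i}-2)=c_p$.

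Let $n'=n\ell_1\cdots\ell_s$. Take $u$ and $\lambda'$ from Lemma \ref{extend}, and set
$$\theta=\sum_{\sigma\in G_{n'}}\lambda'(\sigma y_{n'})\,\sigma^{-1},\qquad b=u\prod_{i=1}^s(a_{\ell_i}-2).$$
Then b) holds. We have $\xi(\theta)=\lambda'(y_{n'}(\xi))$ for all $\xi$, which gives d). For $\chi\in\widehat G_n$, (H1) gives $y_{n'}(\chi)=\prod_i(a_{\ell_i}-2)\,y_n(\chi)$, and c) follows.

It remains to construct $X$. Let $C=\Gal(H_{n'}/H_n)$, so that $\widehat C[m]\simeq(\Z/m\Z)^s$. Raising to the $m$th power in $1\to\widehat G_n\to\widehat G_{n'}\to\widehat C\to1$ gives an exact sequence
$$\widehat G_{n'}[m]\longrightarrow\widehat C[m]\longrightarrow\widehat G_n/\widehat G_n^{\,m}.$$
The image of the first map thus has index at most $|G_n|$. Write this image as $\prod_{i=1}^s\Z/p^{k_i}\Z$ with $0\leq k_i\leq k$. At most $|G_n|$ of the $k_i$ are smaller than $k$, so it contains a copy of $(\Z/m\Z)^t$. Lift a basis of this copy to $\widehat G_{n'}[m]$, and let $X$ be the group generated by the lifts. It maps isomorphically onto the copy, which proves a).
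\end{proof}

The last lemma is a statement of Chevalley--Warning type; for $p$-groups it follows from a theorem of Schanuel \cite{sch}. As we need no bound on $t$, we use the familiar device of reducing to symmetric polynomials by Ramsey's theorem.

\begin{lemma}\label{ramsey}
Let $B$ be a finite abelian group and $\delta\geq1$. There is an integer $t$ with the following property. Given elements $\beta_I\in B$, indexed by the subsets $I\subset\{1,\dots,t\}$ with $1\leq|I|\leq\delta$, there is a nonempty $J\subset\{1,\dots,t\}$ such that
$$\sum_{I\subset J,\ 1\leq|I|\leq\delta}\beta_I=0.$$
\end{lemma}
\begin{proof}
Put $w=|B|\cdot\delta!$. By Ramsey's theorem, if $t$ is large in terms of $|B|$ and $\delta$, there is a set $J$ of size $w$ such that, for $I\subset J$, the element $\beta_I$ depends only on $i=|I|$. Call it $\gamma_i$. The sum in question is $\sum_{i=1}^\delta\binom wi\gamma_i$. It vanishes because $\binom wi=\frac wi\binom{w-1}{i-1}$ is divisible by $|B|$ for $1\leq i\leq\delta$.
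\end{proof}

\section{Proof of Theorem \ref{main}}

The following proposition is the main step. It requires nothing about the divisibility of the vectors $y_n(\chi)$, so it can be applied repeatedly with different primes.

\begin{proposition}\label{goodp}
Suppose that $c_p=0$, and let $m=p^k$ with $k\geq1$. Let $S\subset\widehat G_n$ be a set of characters with $y_n(\chi)\neq0$ for all $\chi\in S$. Then there are a level $n'$ divisible by $n$ and a character $\psi\in\widehat G_{n'}$ of order $m$ such that $\langle\psi\rangle\cap\widehat G_n=\{1\}$ and
$$y_{n'}(\chi\psi^j)\neq0\quad\text{for all }\chi\in S\text{ and all }j\in\Z.$$
\end{proposition}
\begin{proof}
For each $\chi\in S$, the homomorphisms vanishing on $y_n(\chi)$ form a subgroup of smaller rank in $\Hom(E(H_n),\Z)$. We can therefore choose $\lambda$ with $\lambda(y_n(\chi))\neq0$ for all $\chi\in S$. These numbers lie in $R=\Z[\zeta_{m|G_n|}]$. Fix $a\geq1$ such that none of them lies in $p^aR$.

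Let $t$ be the integer given by Lemma \ref{ramsey} for
$$\delta=a\varphi(m),\qquad B=(R/p^aR)^{S\times\Z/m\Z}.$$
With this $t$, take $n'$, $X$, $\theta$ and $b$ from Lemma \ref{theta}. As $c_p=0$, the integer $b$ is prime to $p$. Hence
\begin{equation}\label{nonzero}
\chi(\theta)\notin p^aR\quad\text{for all }\chi\in S.
\end{equation}

Write $\theta=\sum_\sigma e_\sigma\sigma$, and let $\psi_1,\dots,\psi_t$ be a basis of $X$. For $I\subset\{1,\dots,t\}$, $\chi\in S$ and $j\in\Z/m\Z$, put
$$\beta_I(\chi,j)=\sum_{\sigma\in G_{n'}}e_\sigma\,\chi(\sigma)\prod_{i\in I}\bigl(\psi_i(\sigma)^j-1\bigr)\in R.$$
Thus $\beta_\emptyset(\chi,j)=\chi(\theta)$. For a subset $J$, let $\psi_J=\prod_{i\in J}\psi_i$. Expanding $\prod_{i\in J}\bigl(1+(\psi_i(\sigma)^j-1)\bigr)$, we obtain
\begin{equation}\label{expand}
(\chi\psi_J^j)(\theta)=\sum_{I\subset J}\beta_I(\chi,j).
\end{equation}

Each factor $\psi_i(\sigma)^j-1$ is divisible by $1-\zeta_m$, and $(1-\zeta_m)^{\varphi(m)}\in pR$. So the terms of \eqref{expand} with $|I|>\delta$ lie in $p^aR$. For $1\leq|I|\leq\delta$, the residues of the numbers $\beta_I(\chi,j)$ form an element $\beta_I\in B$. Lemma \ref{ramsey} now gives one nonempty set $J$ such that
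$$(\chi\psi_J^j)(\theta)\equiv\chi(\theta)\pmod{p^aR}\quad\text{for all }\chi\in S\text{ and all }j.$$
By \eqref{nonzero} the left side is nonzero, and so $y_{n'}(\chi\psi_J^j)\neq0$ by Lemma \ref{theta} d).

Since $J$ is nonempty, $\psi=\psi_J$ has order exactly $m$. It lies in $X$, so $\langle\psi\rangle\cap\widehat G_n=\{1\}$.
\end{proof}

We can now realize any abelian group whose order is not divisible by an exceptional prime.

\begin{tm}\label{regular}
Suppose that $E/F$ has analytic rank $1$. Let $G$ be a finite abelian group such that $c_p=0$ for all primes $p$ dividing $|G|$. Then there is an extension $L/F$ with group $G$, contained in some $H_n$, such that $y_n(\chi)\neq0$ for every character $\chi$ of $\Gal(L/F)$. In particular, $L'(E/F,\chi,1)\neq0$ for all these characters, and $E(L)\otimes\C\simeq\C[G]$.
\end{tm}
\begin{proof}
Write $G$ as a product of cyclic groups of prime power order. We construct a level $n$ and a subgroup $A\subset\widehat G_n$ isomorphic to $G$, with $y_n(\chi)\neq0$ for all $\chi\in A$, by induction on the number of factors.

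For the trivial group we take $n=1$ and use (H2). To add a cyclic factor of order $p^k$, apply Proposition \ref{goodp} with $S=A$, and replace $n$ by $n'$ and $A$ by $A\times\langle\psi\rangle$.

Let $L$ be the field cut out by the final $A$. The last assertions follow from (H2) and Lemma \ref{dihedral} b).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $F$ be one of the fields given by (H4). By Lemma \ref{cp} b), we have $c_p=0$ for all $p\mid d$.

If $d$ is even, apply Theorem \ref{regular} with $G$ cyclic of order $d/2$, and take $K=L$. If $d$ is odd, apply it with $G$ cyclic of order $d$, and take for $K$ the subfield of $L$ fixed by $\tau$. In both cases $K$ has degree $d$, and Lemma \ref{dihedral} gives the stated rank and analytic rank.

In both cases the normal closure of $K$ is $L$, which contains $F$. There are infinitely many choices of $F$, and a number field has only finitely many quadratic subfields. We therefore obtain infinitely many $K$.
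\end{proof}

\section{Arbitrary elliptic curves over $\Q$}

In this section we prove Theorem \ref{general}. When $c_p>0$, every auxiliary prime makes the integer $b$ more divisible by $p$, and the proof of Proposition \ref{goodp} no longer applies. We can still find one character of nearly the required order.

\begin{proposition}\label{badp}
Let $p$ be any prime, let $k\geq1$, and suppose that $y_n(\chi)\neq0$. Then there are a level $n'$ divisible by $n$ and a character $\psi\in\widehat G_{n'}$ of order $p^j$, with $k-c_p\leq j\leq k$, such that $y_{n'}(\chi\psi)\neq0$.
\end{proposition}
\begin{proof}
If $k\leq c_p$, take $n'=n$ and $\psi=1$. Otherwise put $h=k-c_p-1\geq0$ and $R=\Z[\zeta_{|G_n|}]$. Choose $\lambda$ and $a\geq1$ with $\lambda(y_n(\chi))\notin p^aR$. Apply Lemma \ref{theta} with $m=p^k$ and $t=a+c_p(|G_n|+1)$. Then
\begin{equation}\label{valb}
v_p(b)\leq(c_p+1)t-a.
\end{equation}
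By Lemma \ref{theta} d), it is enough to find $\psi\in X$ of order greater than $p^h$ with $(\chi\psi)(\theta)\neq0$. Suppose that there is none.

Let $Q\simeq(\Z/p^k\Z)^t$ be the quotient of $G_{n'}$ with character group $X$. Write $\theta=\sum_\sigma e_\sigma\sigma$, and define $f:Q\to R$ by
$$f(x)=\sum_{\sigma\mapsto x}e_\sigma\chi(\sigma).$$
Then $\sum_x f(x)\psi(x)=(\chi\psi)(\theta)$ for $\psi\in X$. By Fourier inversion, $f$ is a linear combination of characters of order dividing $p^h$. It is therefore constant on the cosets of the subgroup of $p^h$th powers in $Q$, which has order $p^{(c_p+1)t}$. It follows that
$$b\,\lambda(y_n(\chi))=\chi(\theta)=\sum_{x\in Q}f(x)\in p^{(c_p+1)t}R.$$
By \eqref{valb} this forces $\lambda(y_n(\chi))\in p^aR$, a contradiction.
\end{proof}

\begin{proposition}\label{linear}
There is a constant $c>0$, depending only on $E$ and $F$, with the following property. Suppose that $y_n(\chi_0)\neq0$ for a character $\chi_0$ of order $q$, where $q$ is either $1$ or an odd prime with $c_q=0$. Then for every multiple $d$ of $q$ there is a number field $K$ of degree $d$ with $\rank E(K)\geq cd-1$.
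\end{proposition}
\begin{proof}
Let $\mathcal P$ be the finite set of primes with $c_p>0$, and put
$$c=\frac13\prod_{p\in\mathcal P}p^{-c_p}\Bigl(1-\frac1p\Bigr).$$
Write $d=qd_1d_2$, where all prime factors of $d_1$ lie in $\mathcal P$ and no prime factor of $d_2$ does.

Starting from $\chi_0$, apply Proposition \ref{badp} once for each prime power exactly dividing $d_1$. This gives a level $n_1$ and a character $\chi_1$ of order $qm_1$ with $y_{n_1}(\chi_1)\neq0$, where
$$m_1\mid d_1,\qquad m_1\geq d_1\prod_{p\in\mathcal P}p^{-c_p}.$$
The same nonvanishing holds for all $\varphi(qm_1)$ generators of $\langle\chi_1\rangle$.

Starting from the set of these generators, apply Proposition \ref{goodp} once for each prime power exactly dividing $d_2$. We obtain a level $n_2$ and a group $A\subset\widehat G_{n_2}$ of order $qm_1d_2$, in which at least $\varphi(qm_1)d_2\geq2cd$ characters satisfy $y_{n_2}(\chi)\neq0$. The $2$-Sylow subgroup of $A$ is cyclic, so at most two of them have $\chi^2=1$.

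By Lemma \ref{dihedral} a), $E$ has rank at least $cd-1$ over a field of degree $|A|$. Since $|A|$ divides $d$, this field is contained in a field of degree $d$.
\end{proof}

When the analytic rank is at least $2$, we cannot start from the trivial character. To find another one we use Kolyvagin's derived points, which we now recall from \cite[\S\S 3--4]{gro}.

Let $q$ be an odd prime. Let $n$ be a level all of whose prime factors $\ell$ are inert in $F$ and satisfy $\ell+1\equiv a_\ell\equiv0\pmod q$. Then $C=\Gal(H_n/H_1)$ is the product of cyclic groups $\langle\sigma_\ell\rangle$ of order $\ell+1$, for $\ell\mid n$. Let $T$ be a set of representatives for $G_n/C$, and put
$$P_n=\sum_{\sigma\in T}\sigma\prod_{\ell\mid n}\Bigl(\sum_{i=0}^{\ell}i\sigma_\ell^i\Bigr)y_n.$$
The class of $P_n$ modulo $qE(H_n)$ does not depend on $T$.

Burungale, Castella, Grossi and Skinner \cite{bcgs}, following work of W.~Zhang \cite{zha}, proved the refined form of Kolyvagin's conjecture, which expresses the common divisibility of these points in terms of the Tamagawa numbers of $E$. We need only the following consequence.

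\begin{itemize}
\item[(H5)] Suppose that $E$ does not have complex multiplication. For all but finitely many primes $q$ of good ordinary reduction that split in $F$, there is an $n$ as above with $P_n\notin qE(H_n)$.
\end{itemize}

\begin{lemma}\label{start}
Suppose that $c_q=0$, that $q\nmid|G_1|$, and that $P_n\notin qE(H_n)$. Then $y_n(\chi_0)\neq0$ for some character $\chi_0$ of order $1$ or $q$.
\end{lemma}
\begin{proof}
Let $U$ be the group of $q$th powers in $G_n$. Since $q\nmid|G_1|$, the group $U$ surjects onto $G_1$, and $U\cap C=\prod_{\ell\mid n}\langle\sigma_\ell^q\rangle$. We may therefore choose $T\subset U$. As $q\mid\ell+1$, we have
$$\sum_{i=0}^{\ell}i\sigma_\ell^i\equiv\Bigl(\sum_{i=0}^{q-1}i\sigma_\ell^i\Bigr)\sum_{\sigma\in\langle\sigma_\ell^q\rangle}\sigma\pmod{q\Z[G_n]}.$$
Hence $P_n$ is congruent modulo $qE(H_n)$ to a $\Z[G_n]$-multiple of $z=\sum_{\sigma\in U}\sigma y_n$. In particular, $z\notin qE(H_n)$.

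By Lemma \ref{cp} c), every torsion point of $E(H_n)$ has order prime to $q$ and so lies in $qE(H_n)$. Thus $z$ has infinite order. In $E(H_n)\otimes\C$, the point $z$ is the average of the vectors $y_n(\chi)$ over the characters $\chi$ trivial on $U$. One of these vectors is therefore nonzero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
It is enough to find a constant for each part separately.

For a), use (H4) to fix an admissible $F$ over which $E$ has analytic rank $1$. By (H2), Proposition \ref{linear} applies with $\chi_0=1$.

For b), use (H4) to choose a quadratic twist $E'$ of analytic rank at most $1$, isomorphic to $E$ over $\Q(\sqrt e)$. By a), there is a field $K'$ of degree $d/2$ with $\rank E'(K')\geq c'd/2-1$, where $c'>0$ depends only on $E'$. Take for $K$ any field of degree $d$ containing $K'(\sqrt e)$.

For c), fix an admissible $F$. Let $\mathcal Q$ be the set of odd primes $q$ for which $c_q=0$, $q\nmid|G_1|$, and the conclusion of (H5) holds. The supersingular primes of $E$ have density zero \cite{ser2}, so $\mathcal Q$ contains a set of primes of density $1/2$. By Lemma \ref{start} and Proposition \ref{linear}, the required field exists, with one and the same constant $c$, whenever $d$ has a prime factor in $\mathcal Q$. Since $\sum_{q\in\mathcal Q}1/q$ diverges, the remaining integers have density zero.
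\end{proof}

\end{document}
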